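# The geodesic flow determines generic Riemannian metrics of finite smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic $C^k$ metric on a closed manifold of dimension at least three is determined up to isometry, among all $C^k$ metrics, by the differentiable conjugacy class of its geodesic flow. Here $k$ is any sufficiently large integer, and no assumption is made on the curvature. Except on manifolds that rationally resemble spheres and projective spaces, the conjugacy need only be as smooth as the flow.

## 1 Introduction

The geodesic flow $\Phi^t$ of a closed Riemannian manifold $(M,g)$ moves unit tangent vectors along geodesics. A *conjugacy* to the geodesic flow $\Phi'^t$ of $(M',g')$ is a homeomorphism $\varphi$ of the unit tangent bundles with $\varphi\circ\Phi^t=\Phi'^t\circ\varphi$ for all $t$. It need not respect the projections to $M$ and $M'$. The conjugacy rigidity problem asks when a conjugacy of given regularity forces the two manifolds to be isometric ([CK], [Z] Problem 3.2, [BM]).

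There are counterexamples. Weinstein observed that Zoll spheres of the same period have conjugate flows. Croke and Kleiner constructed non-isometric metrics with conjugate flows on every manifold of dimension at least two [CK].

The positive results known to us assume special geometry. They concern negatively curved surfaces ([O], [C]), manifolds with a parallel vector field [CK], negatively curved locally symmetric spaces [BCG], and two-step nilmanifolds [GMS]. In variable curvature and higher dimension, Guillarmou and Lefeuvre proved that a nonpositively curved Anosov metric is determined among nearby metrics by its marked length spectrum [GL]. Cekić and Lefeuvre extended this to generic Anosov metrics of high finite smoothness [CL]. Their theorem, the closest to ours, uses less data than a differentiable conjugacy, but it requires the flow to be Anosov and the two metrics to be close.

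We show that conjugacy rigidity holds generically in dimension at least three, for metrics of high finite smoothness. The second metric need not be generic or close to the first, and nothing is assumed about the dynamics.

The reason is that a fine oscillation of $g$ leaves a trace on the conjugacy at a frequency determined by a Jacobi field. An oscillation of $g'$ can cancel this trace only if it has the same frequency. We show that too many coincidences of frequencies force an isometry, while an uncancelled trace is amplified by the flow until it contradicts the smoothness of the conjugacy.

Several ingredients have predecessors. Playing a small perturbation against a bound on a conjugacy is an idea used for centralizers in [BCW]. The relation between Jacobi fields and singularities of integrals over geodesics is familiar from [GU]. That generic metrics have no local isometries was shown in [S].

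## 2 Main Theorem

All manifolds are smooth, closed and connected. Let $\mathcal M^k$ be the Baire space of $C^k$ metrics on $M$. We identify the unit tangent bundle of every metric with $P=(TM\setminus0)/\mathbb R_{>0}$. The geodesic flow of $g\in\mathcal M^k$ is then a $C^{k-1}$ flow on $P$. Differentiable conjugacies are understood to be diffeomorphisms.

**Definition 2.1.** We call $M$ *monogenic* if $\pi_1(M)$ is finite and the rational cohomology ring of the universal cover is generated by one element.

Spheres and projective spaces are monogenic. Manifolds with infinite fundamental group and nontrivial products are not.

**Theorem 2.2.** *For each $n\ge3$ there is an integer $k_0(n)$ with the following property. If $\dim M=n$ and $k_0(n)\le k<\infty$, there is a residual set $\mathcal G\subset\mathcal M^k$ such that $(M,g)$ and $(M',g')$ are isometric whenever $g\in\mathcal G$, $g'$ is a $C^k$ metric, and their geodesic flows have a conjugacy $\varphi$ satisfying one of the following conditions.*

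1. *$\varphi$ is of class $C^{k-1}$ and $M$ is not monogenic.*
2. *$\varphi$ is of class $C^{k-1,\mu}$ for some $\mu>0$.*

In particular, on every closed manifold of dimension at least three, a generic $C^k$ metric is $C^k$ conjugacy rigid.

**Remark 2.3.** The regularity in (1) is that of the flow itself. Any two geodesic flows of $C^k$ metrics in the same dimension are locally conjugate in this class, by the flow box theorem, so (1) is a global statement. We do not settle the case $k=\infty$, the case of merely continuous conjugacies, or the class $C^{k-1}$ on monogenic manifolds. The number $k_0(n)$ involves a Łojasiewicz exponent, which we do not compute.

## 3 Proof of the Theorem

Subsection 3.1 reduces the theorem to showing that certain closed sets of metrics have no interior. Subsection 3.2 finds Jacobi fields that grow in both time directions, and Subsection 3.3 selects among them one whose frequency is unavailable to $g'$. Subsection 3.4 computes the effect of an oscillating perturbation.

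Let $\pi:P\to M$ be the projection, $V=\ker d\pi$, $X$ the generator of the flow, and $\alpha$ the Liouville form. Primes denote the corresponding objects for $g'$. We use the following standard facts.

* The flow preserves $\alpha$, we have $\alpha(X)=1$, and $X,V,[X,V]$ span $TP$.
* For $\xi\in\ker\alpha$, the field $J(t)=d\pi\,d\Phi^t\xi$ is a normal Jacobi field, and $d\alpha$ corresponds to the Wronskian. Since $d\Phi^t$ is symplectic on $\ker\alpha$, it has norm comparable to that of its inverse.
* Identifying $V_z$ with $z^\perp$, the covector
$$\eta_v=\langle v,d\pi(\cdot)\rangle=d\alpha(v,\cdot)\qquad(v\in V_z)$$
annihilates $X$ and $V$.

For a diffeomorphism $F$ we write $F_*\eta=\eta\circ dF^{-1}$. For a conjugacy $\varphi$ we put
$$\beta=\varphi^*\alpha'-\alpha .$$
This form is invariant under the flow, and $\beta(X)=0$.

### 3.1 Curvature invariants

Let $S$ be the scalar curvature. Put
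$$\iota_g=(S,\Delta S,\dots,\Delta^{2n}S),\qquad I_g=\Big(\iota_g,\ \big(\langle d\Delta^iS,d\Delta^jS\rangle\big)_{0\le i,j\le 2n}\Big).$$
These depend on at most $4n+3$ derivatives of $g$. We assume $k\ge4n+4$.

**Lemma 3.1.** *The metrics for which $\iota_g:M\to\mathbb R^{2n+1}$ is an embedding form an open dense subset of $\mathcal M^k$.*

**Proof.** Openness is clear. Let $p$ be a homogeneous polynomial of degree $2j+2$, respectively $2j+3$, in normal coordinates at $x$. The variation $(1+\epsilon p)g$ changes $\Delta^jS(x)$, respectively $d\Delta^jS(x)$, by a nonzero multiple of $\epsilon\Delta_0^{j+1}p$, where $\Delta_0$ is the Euclidean Laplacian. It leaves quantities of lower order unchanged. Hence the map from jets of $g$ to $1$-jets of $\iota_g$ is a submersion.

Noninjective differentials have codimension $n+2>n$, and the diagonal of $\mathbb R^{2n+1}\times\mathbb R^{2n+1}$ has codimension $2n+1>2n$. Density follows from multijet transversality. $\square$

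**Lemma 3.2.** *Suppose that the flows of $g$ and $g'$ are $C^2$ conjugate, $\iota_g$ is an embedding, and $I_g(M)\subset I_{g'}(M')$. Then the two manifolds are isometric.*

**Proof.** The volumes are equal [CK]. Indeed, for $\alpha_t=\alpha+t\beta$, Stokes' theorem gives
$$\frac d{dt}\int_P\alpha_t\wedge d\alpha_t^{n-1}=n\int_P\beta\wedge d\alpha_t^{n-1}.$$
The last integrand is a top form annihilated by $X$, so it vanishes.

Let $Z=I_{g'}^{-1}(I_g(M))$, a closed subset of $M'$. Compose $\iota_{g'}$ with a $C^1$ left inverse of $\iota_g$ defined near $\iota_g(M)$. We obtain a $C^1$ map $F$ from a neighborhood of $Z$ to $M$, with $F(Z)=M$. Equality of the Gram matrices shows that $dF$ is a linear isometry at each point of $Z$.

The area formula gives $\operatorname{vol}Z\ge\operatorname{vol}M=\operatorname{vol}M'$, so $Z=M'$. Thus $F$ is a Riemannian covering between manifolds of equal volume, hence an isometry. $\square$

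Fix $M'$, a nonempty open set $U\subset M$ and an integer $N$. All norms are measured with fixed finite atlases and smooth background metrics.

**Definition 3.3.** A *partner* of $g$ is a metric $g'$ on $M'$ together with a conjugacy $\varphi$ such that:

* $g'$ and its inverse matrix are bounded by $N$ in $W^{k,\infty}$;
* $\varphi$ and $\varphi^{-1}$ are bounded by $N$ in $W^{k-1,\infty}$;
* for all $x\in U$ and $x'\in M'$,
$$|I_g(x)-I_{g'}(x')|\ge1/N. \tag{1}$$

Let $\mathcal E=\mathcal E(M',U,N)\subset\mathcal M^k$ be the set of metrics that have a partner.

If $g_\nu\to g$ in $C^{k-1}$, then any sequence of partners of $g_\nu$ has a subsequence converging in $C^{k-1}\times C^{k-2}$ to a partner of $g$. In particular $\mathcal E$ is closed, and the partners of a fixed metric form a compact set. Our aim is to show that $\mathcal E$ has no interior.

### 3.2 Behavior at large time

From now on $g$ is smooth and $\Lambda$ is a large parameter. Constants implied by $\lesssim$ and $\gtrsim$ may depend on $g,U,M',N,k$, but not on $\Lambda$ or on the partner. A quantity is *moderate* if it is $\lesssim\Lambda^C$ with $C$ depending only on $n$. It is essential that $C$ does not depend on $k$.

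**Lemma 3.4.** *If $M$ is not monogenic, then for every $x\in M$ and all large $T$,*
$$\max_{\pi(z)=x,\ 0\le t\le T}\|d\Phi^t_z\|\gtrsim T^{1/(n-1)}.$$

**Proof.** We use the counting argument of Berger and Bott ([BB], [P]). Let $n_T(x,y)$ be the number of geodesics from $x$ to $y$ of length at most $T$. The area formula gives
$$\int_Mn_T(x,y)\,dy=\int_0^T\!\!\int_{\pi^{-1}(x)}\big|\det(d\pi\,d\Phi^t|_V)\big|\,dz\,dt.$$
It therefore suffices to prove $n_T(x,y)\gtrsim T^2$ for almost all $y$.

In the Pontryagin algebra $H_*(\Omega M;\mathbb Q)$, a product of $j$ elements of a fixed finite set is represented by loops of speed $O(j)$. By Morse theory, it suffices to find a finite set whose products of length at most $j$ span a space of dimension $\gtrsim j^2$. By the Milnor–Moore theorem [MM], $H_*(\Omega\widetilde M;\mathbb Q)$ is the enveloping algebra of $\pi_*(\Omega\widetilde M)\otimes\mathbb Q$. Hence ordered monomials in independent elements of $\pi_{\rm odd}(\widetilde M)\otimes\mathbb Q$ are independent.

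If $\pi_1(M)$ is finite, the rational cohomology of $\widetilde M$ needs two generators. This implies $\dim\pi_{\rm odd}(\widetilde M)\otimes\mathbb Q\ge2$ [VS], and we use two such elements.

If $\pi_1(M)$ is infinite and not virtually cyclic, its growth is at least quadratic [J], and we use its generators.

If $\pi_1(M)$ is virtually $\mathbb Z$, then $\widetilde M$ has two ends, so $H_{n-1}(\widetilde M;\mathbb Q)\cong H^1_c(\widetilde M;\mathbb Q)\ne0$. It follows that $\pi_{\rm odd}(\widetilde M)\otimes\mathbb Q\ne0$. Otherwise $\widetilde M$ would rationally be a nontrivial product of even Eilenberg–MacLane spaces, with homology in arbitrarily high degrees. We use one such class and an element of infinite order in $\pi_1(M)$. $\square$

**Lemma 3.5.** *Suppose that $A_t=d\Phi^t_z$ satisfies $\|A_t\|\lesssim\Lambda$ on an interval of length $T\ge1$ containing $0$. Put $\epsilon=\Lambda^{-4}T^{-1}$. In normal coordinates at $z$ and $\Phi^tz$,*
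$$\Phi^t(y)=\epsilon A_tF_t(y/\epsilon)\qquad(|y|\le\epsilon/2),$$
*where $\|F_t-\mathrm{id}\|_{C^j}\lesssim_j\Lambda^{-1}$ for every $j$.*

**Proof.** In normal coordinates moving along the orbit, the equation is $\dot y=B(t)y+Q(t,y)$. Here $Q$ has bounded derivatives and vanishes to second order at $y=0$. Substitute $y=\epsilon A_tu$ and divide time by $T$. The new right side is $T\epsilon^{-1}A_t^{-1}Q(t,\epsilon A_tu)$. On the unit ball, each of its $C^j$ norms is $\lesssim_j T\epsilon\Lambda^3=\Lambda^{-1}$. $\square$

**Proposition 3.6.** *Suppose that $M$ is not monogenic. For every large $\Lambda$ there are moderate times $T_-\le-1$, $T_+\ge1$ and a coordinate ball $B$ in the total space of $V$, with moderate inverse radius, such that every $(z,v)\in B$ satisfies:*

1. *$\pi(z)\in U$ and $1/2\le|v|\le2$;*
2. *for $T_--1\le t\le T_++1$, we have $\|d\Phi^t_z\|\lesssim\Lambda$, and the derivatives of $\Phi^t$ at $z$ of any order fixed in terms of $n$ are moderate;*
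3. *$|d\Phi^{T_\pm}v|\gtrsim\Lambda$.*

**Proof.** Fix $x\in U$. By Lemma 3.4, along some orbit starting over $x$ the norm of $d\Phi^t$ first reaches $\Lambda^3$ at a moderate time $T$. By Lemma 3.5, $\|d\Phi^T\|\gtrsim\Lambda^3$ on a small ball $B_1$ about its initial point, with moderate inverse radius.

The flow preserves a smooth measure. Hence there are $z_1\in B_1$ and a moderate integer $j\ge1$ with $z_0=\Phi^{jT}z_1\in B_1$. Since
$$d\Phi^T_{z_1}=d\Phi_{z_0}^{-(j-1)T}\circ\big(d\Phi_{z_0}^{-jT}\big)^{-1},$$
the norm of $d\Phi^t_{z_0}$ exceeds $\Lambda$ at a moderate negative time, as well as at $t=T$. Let $t_-<0<t_+$ be the times closest to $0$ at which it equals $\Lambda$. They tend to $\mp\infty$ respectively as $\Lambda\to\infty$.

Fix a small $\tau_0>0$. Any two of the three spaces $d\Phi^{-\tau}V_{\Phi^\tau z_0}$, $\tau\in\{0,\tau_0,2\tau_0\}$, are uniformly complementary in $\ker\alpha$. So for each sign, $d\Phi^{t_\pm}$ has norm $\gtrsim\Lambda$ on at least two of them. One space therefore works for both signs. In it, take a maximally expanded unit vector for each sign. One of these two vectors, or their sum, is expanded by $\gtrsim\Lambda$ for both signs.

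Transport this vector to $\Phi^\tau z_0$, normalize it, and put $T_\pm=t_\pm-\tau$. Lemma 3.5 provides the ball $B$ around it. $\square$

### 3.3 Frequencies common to the two metrics

For a local conjugacy $\Psi$ and $v\in V_z$, put
$$e(z,v,s)=\big((\Phi'^s\circ\Psi)_*\eta_v\big)\big|_{V'}.$$
Its vanishing means that the transported frequency $\eta_v$ is the pullback of a covector on $M'$. Given a function $\sigma(z,v)$, put
$$f(z,v)=\big(e(z,v,\sigma(z,v)),\ \beta(v)\big),\qquad\beta=\Psi^*\alpha'-\alpha .$$

**Lemma 3.7.** *There is $d=d(n)$ with the following property. Let $g,g',\Psi,\sigma$ be smooth germs, with $\Psi$ a local diffeomorphism at $z_0$, $v_0\in V_{z_0}\setminus0$, and $\sigma(z_0,v_0)=0$. If $\Psi_*X-X'$ and $f$ vanish to order $d$ at the base points, then $I_g(\pi z_0)=I_{g'}(\pi'\Psi z_0)$.*

**Proof.** We write $\equiv$ for equality of jets at the base point up to order $d-c$. The integer $c$ may increase at each step, but is independent of $d$.

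*Step 1.* We have $\beta|_V\equiv0$, $\beta(X)\equiv0$ and $L_X\beta\equiv0$. Thus $\beta([X,V])\equiv0$, and so $\Psi^*\alpha'\equiv\alpha$.

*Step 2.* For $u\in V_z$ let $J_u(s)=d\pi'\,d\Phi'^s\,d\Psi u$, a Jacobi field of $g'$. By Step 1, the vanishing of $e$ becomes $J_v(\sigma(z,v))\equiv0$. Differentiating with respect to $v$ in the direction $u$ gives
$$J_u(\sigma)+(\partial_u\sigma)\dot J_v(\sigma)\equiv0 .$$
The Wronskian of $J_u$ and $J_v$ is $\equiv d\alpha(u,v)=0$, so $(\partial_u\sigma)|\dot J_v(\sigma)|^2\equiv0$. At the base point $\dot J_v\ne0$. Hence $\sigma$ may be replaced by a function of $z$ alone, and $J_u(\sigma)\equiv0$ for every $u$.

*Step 3.* Write the unit vector $\Phi'^{\sigma(z)}\Psi(z)$ in coordinates as $(\psi(z),\theta(z))$, with $\psi(z)\in M'$. Step 2 says that $u\psi\equiv(u\sigma)\theta$ for vertical fields $u$.

Let $u_1,u_2$ be distinct vertical coordinate fields, which exist since $n\ge3$. Put $u=(u_2\sigma)u_1-(u_1\sigma)u_2$. Then $u\sigma=0$ and $u\psi\equiv0$, and the identity $u_1u_2\psi=u_2u_1\psi$ gives $u\theta\equiv0$. Therefore $d\Phi'^\sigma d\Psi u\equiv0$, so $u\equiv0$. All vertical derivatives of $\sigma$ and $\psi$ are thus $\equiv0$, and we may replace both by functions of $x=\pi(z)$.

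*Step 4.* Differentiating $\psi$ along $X$ and using homogeneity, we obtain
$$|d\psi(\xi)|_{g'}^2\equiv\big(|\xi|_g+d\sigma(\xi)\big)^2$$
for tangent vectors $\xi$ near $z_0$. Hence the third and fourth derivatives of $|\xi|_g\,d\sigma(\xi)$ with respect to $\xi$ are $\equiv0$.

These derivatives depend linearly and injectively on $d\sigma$. Indeed, the cubic and quartic terms of $\sqrt{1+|y|^2}\,(c_0+c\cdot y)$ are $\frac12|y|^2\,c\cdot y$ and $-\frac18c_0|y|^4$. It follows that $d\sigma\equiv0$ and $\psi^*g'\equiv g$. For large $d$ this holds to order $4n+3$, which proves the lemma. $\square$

We need a quantitative form. Recall the Łojasiewicz inequality ([BCR] 2.6.2 and 2.6.6): if $F,G$ are continuous semialgebraic functions on a closed semialgebraic set and $F^{-1}(0)\subset G^{-1}(0)$, then $|G(p)|^L\le C(1+|p|)^L|F(p)|$ for some $C,L$.

Use affine coordinates on the fibers of $P$ and $P'$. Let $p$ consist of the base points, the $(d+2)$-jets of $g,g',\Psi,\sigma$, the inverses of the matrices $g,g',d\Psi$, and $1/|v_0|$. The data for which $\Psi_*X-X'$ vanishes to order $d$ form a closed semialgebraic set. On it, the $d$-jet $j^df$ and $I_g-I_{g'}$ are continuous semialgebraic functions. All jets are realized by smooth germs, so Lemma 3.7 gives
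$$|I_g(\pi z_0)-I_{g'}(\pi'\Psi z_0)|^L\le C(1+|p|)^L\,|j^df(z_0,v_0)|, \tag{2}$$
with $C,L$ depending only on $n$.

Now let $B,T_\pm$ be as in Proposition 3.6, and define $e$ with $\Psi=\varphi$ for a partner $(g',\varphi)$.

**Definition 3.8.** A pair $(z,v)\in B$ is *$w$-visible* for this partner if at least one of the following holds:

(a) $|e(z,v,s)|>w$ for all $s\in[T_-,T_+]$;

(b) $|\beta(v)|>w$.

**Proposition 3.9.** *There is $K=K(n)$ such that, if $k\ge d+5$ and $\Lambda$ is large, every partner of $g$ has a $\Lambda^{-K}$-visible pair in $B$. Property (3) of Proposition 3.6 is not needed here.*

**Proof.** Put $w=\Lambda^{-K}$ and suppose that no pair is visible. All exponents of moderate quantities below are independent of $K$.

Since $\Phi'^s\varphi=\varphi\Phi^s$, the derivatives of $e$ up to order $d+2$ are moderate. The covector $\zeta=(\varphi\Phi^s)_*\eta_v$ annihilates $X'$ and has norm $\gtrsim\Lambda^{-1}$. For a vertical field $u$ we have $\partial_s(\zeta(u))=\zeta([X',u])$. Therefore
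$$|e|+|\partial_se|\gtrsim\Lambda^{-1}. \tag{3}$$

Take a cube $Q\subset B$ of side $\epsilon=\Lambda^{-C_1}$, with $C_1=C_1(n)$ large, and divide $[T_-,T_+]$ into moderately many intervals of length at most $\epsilon$. For one of these intervals, the set $H\subset Q$ on which $|e|\le w$ at some time of the interval has $|Q|/|H|$ moderate.

By (3), near one such point and time, some component of $e$ has $s$-derivative $\gtrsim\Lambda^{-1}$ in absolute value. If $C_1$ and then $K$ are large, the implicit function theorem gives a zero $s=\sigma(z,v)$ of this component on all of $Q$. The derivatives of $\sigma$ up to order $d+2$ are moderate. On $H$, the time $\sigma$ differs from the time at which $|e|\le w$ by a moderate multiple of $w$. Since also $|\beta(v)|\le w$, the corresponding function $f$ satisfies $|f|\lesssim\Lambda^Cw$ on $H$.

Subdivide $Q$ into cubes of side comparable to $\ell=w^{1/(d+1)}$, and choose one, $Q'$, in which the density of $H$ is at least its density in $Q$. The Remez inequality [BG] states that a polynomial of degree $d$ satisfies
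$$\sup_{Q'}|p|\le\big(C|Q'|/|H\cap Q'|\big)^d\sup_{H\cap Q'}|p|.$$
Apply it to the Taylor polynomial of $f$ at the center $(z_0,v_0)$ of $Q'$. We get
$$|j^df(z_0,v_0)|\lesssim\Lambda^C\ell^{-d}(w+\ell^{d+1})\lesssim\Lambda^{C}\ell .$$

Put $s_0=\sigma(z_0,v_0)$ and apply (2) to $\Psi=\varphi\Phi^{s_0}$ and $\sigma-s_0$, whose data are moderate. By (1),
$$N^{-L}\lesssim\Lambda^{C-K/(d+1)}.$$
This is impossible for large $\Lambda$ once $K>C(d+1)$. $\square$

### 3.4 Behavior at small scale

Suppose that $\mathcal E$ has an interior point. By the bumpy metric theorem [A], its interior contains a smooth metric $g$ with only countably many closed geodesics. Fix a large $\Lambda$, take $B,T_\pm$ as above, and put
$$r=k-1,\qquad w=\Lambda^{-K},\qquad w_1=w\Lambda^{-2},\qquad w_2=w\Lambda^{-3}.$$

**(i) The perturbation.** Visibility is an open condition on the partner and the pair jointly. By compactness there are finitely many nonempty open sets $B_i\subset B$ such that, for every partner of $g$, all pairs of some $B_i$ are $w$-visible.

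Choose $(z_i,v_i)\in B_i$ so that the geodesics $\gamma_i(t)=\pi\Phi^tz_i$ are not closed and the arcs $\gamma_i([T_-,T_+])$ are pairwise disjoint. This is possible because the vectors whose geodesics meet a given arc form a set of dimension at most $n+1<2n-1$.

Near $\gamma_i(0)$ choose a Fermi coordinate $q_i$, scaled so that it vanishes along $\gamma_i$ for small $t$ and has gradient $v_i$ at $\gamma_i(0)$. Each arc has finitely many self-intersections. We can therefore choose smooth cutoffs $0\le\chi_i\le1$ with disjoint supports such that:

* $\chi_i$ vanishes near the other arcs;
* on $[T_-,T_+]$, the function $a_i=\chi_i\circ\gamma_i$ is supported in $(0,w_2)$, and $\int a_i\ge w_2/2$.

Put
$$g_\rho=e^{2h_\rho}g,\qquad h_\rho=\delta\rho^k\sum_i\chi_i\sin(q_i/\rho).$$
We have $\limsup_{\rho\to0}\|h_\rho\|_{C^k}\lesssim\delta$. So we can fix $\delta>0$, *independently of $\Lambda$*, such that $g_\rho\in\mathcal E$ for all small $\rho$.

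Choose partners $(g'_\rho,\varphi_\rho)$. Since $g_\rho\to g$ in $C^{k-1}$, along a sequence $\rho\to0$ they converge to a partner $(g',\varphi)$ of $g$. One of the pairs $(z_i,v_i)$ is visible for it. We fix this pair and drop the index $i$. In the rest of this subsection, $O(\cdot)$ and $o(\cdot)$ refer to $\rho\to0$ with $\Lambda$ fixed.

The generator for $g_\rho$ is $e^{-h_\rho}\big(X+(\nabla h_\rho)^\perp\big)$, the normal component of the gradient being regarded as a vertical vector. Near our orbit it equals $X+Z_\rho$, where, with $W=(\nabla q)^\perp$,
$$
\begin{aligned}
Z_\rho&=\delta\rho^r\chi\cos(q/\rho)\,W+O(\rho^{r+1}),\\
DZ_\rho&=-\delta\rho^{r-1}\chi\sin(q/\rho)\,W\otimes\pi^*dq+O(\rho^r).
\end{aligned}\tag{4}
$$
Note that $W(z)=v$ and $(\pi^*dq)_z=\eta_v$.

**(ii) The coefficient of one frequency.** Let $\Pi=\ker(\varphi^*\alpha')_z$. This hyperplane and all its images under the flow are uniformly transverse to $X$. We identify $\Pi^*$ with the covectors annihilating $X$. Flowing a smooth transversal tangent to $\Pi$ gives coordinates $(t,y)\in\mathbb R\times\Pi$ near the orbit segment, in which $X=\partial_t$.

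Let $\kappa$ be the Schwartz function on $\Pi$ defined by
$$\int\kappa(Y)e^{i\xi(Y)}dY=\vartheta\big((\xi-\eta_v)/w_1\big),$$
where $\vartheta$ is a fixed cutoff supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For a function $F$ and $j\in\{r-1,r\}$, put
$$[F]_j(t)=\rho^{-j}\int_{|Y|\le\rho^{-1/2}}\kappa(Y)F(t,\rho Y)\,dY .$$

All moments of $\kappa$ vanish. Hence polynomials in $y$ of bounded degree with bounded coefficients contribute $o(1)$. So do terms of size $O(|y|^{j+1})$ or $o(1)|y|^j$. By Taylor's formula, if $F_\rho$ is bounded in $W^{j,\infty}$, then $[F_\rho]_j$ is bounded, and for smooth $G$,
$$[G\circ F_\rho]_j=DG\cdot[F_\rho]_j+o(1). \tag{5}$$
In particular, up to $o(1)$, the quantity $[\varphi_\rho]_r(t)$ is a complex tangent vector of $P'$, independent of the chart.

For $t\in\operatorname{supp}a$, the covector $\eta(t)=\pi^*dq$ at $(t,0)$ satisfies $|\eta(t)-\eta_v|\lesssim w_2\ll w_1$. Therefore
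$$\int\kappa(Y)\cos\big(\eta(t)Y\big)\,dY=\frac12,\qquad\int\kappa(Y)\sin\big(\eta(t)Y\big)\,dY=\frac1{2i}. \tag{6}$$

**Lemma 3.10.** *In case (a) of Definition 3.8,*
$$\liminf_{\rho\to0}\max_\pm\big|[\varphi_\rho]_r(T_\pm)\big|\gtrsim\delta w_2\Lambda^{-1}.$$

**Proof.** The conjugacy equation reads
$$\partial_t\varphi_\rho=X'_\rho\circ\varphi_\rho-d\varphi_\rho Z_\rho .$$
We linearize the first term, by an elementary version of Bony's paralinearization [Bo].

Use bundle coordinates $\zeta=(x,p)$ on $P'$ centered at $\varphi_\rho(t,0)$. The field $X'_\rho$ and its $p$-derivatives are bounded in $W^{r,\infty}$. Thus $X'_\rho(x,p)=X'_\rho(x,0)+p\cdot G(x,p)$, with $G$ bounded in $W^{r,\infty}$. Taylor's formula gives
$$X'_\rho(\zeta)=Q(\zeta)+R(x)+O(|\zeta|^{r+1}),$$
where $Q$ is a polynomial, $R(x)=O(|x|^r)$ and $DR(x)=O(|x|^{r-1})$. The important point is that $R$ depends only on the base variable.

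Let $L_t=d\pi'\,d\varphi\,d\Phi^t|_\Pi$. Since $\varphi_\rho\to\varphi$ in $C^1$,
$$R\big(\pi'\varphi_\rho(t,y)\big)=R(L_ty)+O(|y|^{r+1})+o(1)|y|^r .$$
By the choice of $\Pi$, the map $L_t$ takes values normal to the geodesic of $g'$. Hence every element of the image of $L_t^*$ is a covector annihilating $X$ whose transport by $\varphi\Phi^t$ annihilates $V'$. If such a covector were within $w_1$ of $\eta_v$, we would have $|e(z,v,t)|\lesssim\Lambda w_1\ll w$, contrary to (a).

The Fourier transform of $\kappa$ therefore vanishes on the image of $L_t^*$. Equivalently, $\kappa$ has integral zero on each translate of $\ker L_t$. It follows that $[R\circ L_t]_r=o(1)$. Together with (4), (5) and (6), this gives, uniformly in $t$,
$$\frac d{dt}[\varphi_\rho]_r=DX'\cdot[\varphi_\rho]_r-\frac\delta2a(t)\,d\varphi\,W+o(1).$$

This is the variational equation of $X'$ with a source. The vectors $u(t)=d(\varphi\Phi^t)_z^{-1}[\varphi_\rho]_r(t)$ thus satisfy
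$$u(T_+)-u(T_-)=-\frac\delta2\int a(t)\,d\Phi^{-t}W(\Phi^tz)\,dt+o(1).$$
On the support of $a$, the vector in the integrand is close to $v$. So the right side has norm $\gtrsim\delta w_2$. Finally, $\|d(\varphi\Phi^{T_\pm})^{-1}\|\lesssim\Lambda$. $\square$

Let $\beta_\rho=\varphi_\rho^*\alpha'_\rho-\alpha_\rho$. These forms are bounded in $W^{r-1,\infty}$ and converge to $\beta$.

**Lemma 3.11.** *In case (b), taking components in the fixed atlas,*
$$\liminf_{\rho\to0}\max_\pm\big|[\beta_\rho]_{r-1}(T_\pm)\big|\gtrsim\delta ww_2\Lambda^{-1}.$$

**Proof.** In the coordinates $(t,y)$, the invariance of $\beta_\rho$ reads
$$\partial_t\beta_\rho+Z_\rho\cdot\nabla\beta_\rho+\beta_\rho\circ DZ_\rho=0 .$$
The middle term is $O(\rho^r)$. By (4) and (6), the increment of $[\beta_\rho]_{r-1}$ from $T_-$ to $T_+$ is
$$\frac\delta{2i}\int a(t)\,\beta\big(W(\Phi^tz)\big)\,\eta(t)\,dt+o(1).$$
On the support of $a$ we have $|\beta(W)-\beta(v)|\lesssim w_2\ll w$. The increment therefore has norm $\gtrsim\delta ww_2$. Passing to components in the fixed atlas costs a factor $\lesssim\Lambda$, by (5). $\square$

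**(iii) The bound at the ends.** The growth of the Jacobi field gives an estimate in the opposite direction.

**Lemma 3.12.** *Let $\|F_\rho\|_{W^{j,\infty}}\lesssim1$ in the fixed atlas. If property (3) of Proposition 3.6 holds, then*
$$\limsup_{\rho\to0}\big|[F_\rho]_j(T_\pm)\big|\lesssim\Lambda^{-j}.$$
*If the $j$-th derivatives of $F_\rho$ are equicontinuous, the limit is zero, whether or not that property holds.*

**Proof.** Let $A=d\Phi_z^{T_\pm}$. The covector $\eta_v\circ A^{-1}=d\alpha(Av,\cdot)$ annihilates $X$ and has norm $\gtrsim\Lambda$. So there is $b\in\Pi$ with $\eta_v(b)=1$ and $|Ab|\lesssim\Lambda^{-1}$. In particular $|b|\lesssim1$.

Write $\kappa=\partial_b^j\kappa_1$ by dividing its Fourier transform by $(-i\xi(b))^j$. After a translation and a dilation, the transform of $\kappa_1$ is a unimodular constant times $\vartheta(\xi)(1+w_1\xi(b))^{-j}$. Hence $\|\kappa_1\|_{L^1}\lesssim1$, and also $\int\kappa_1=0$.

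Let $R_\rho$ be the remainder in the Taylor expansion of degree $j-1$ of $F_\rho$ at $\Phi^{T_\pm}z$, in a fixed chart. Then $F_\rho(T_\pm,y)$ is the sum of a polynomial, $R_\rho(Ay)$, and $O(|y|^{j+1})$. Integration by parts gives
$$[F_\rho]_j(T_\pm)=(-1)^j\int_{|Y|\le\rho^{-1/2}}\kappa_1(Y)\,\big(\partial_b^j(R_\rho\circ A)\big)(\rho Y)\,dY+o(1).$$
The derivative in the integrand is $\lesssim|Ab|^j\lesssim\Lambda^{-j}$, which proves the first assertion.

For the second, use any $b$ with $\eta_v(b)=1$ and $|b|\lesssim1$. On bounded sets of $Y$, the derivative differs from a constant by $o(1)$, and $\int\kappa_1=0$. $\square$

### 3.5 Proof of Part (1) of Theorem 2.2

Put $k_0=\max\{4n+4,\ d+5,\ \lceil2K\rceil+7\}$, and let $k\ge k_0$. Suppose that $M$ is not monogenic and that $\mathcal E$ has an interior point. Apply Lemma 3.12 to $\varphi_\rho$ with $j=r$ and to $\beta_\rho$ with $j=r-1$. By Lemmas 3.10 and 3.11, for every large $\Lambda$ we have
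$$\delta\Lambda^{-K-4}\lesssim\Lambda^{-(k-1)}\qquad\text{or}\qquad\delta\Lambda^{-2K-4}\lesssim\Lambda^{-(k-2)}.$$
Since $\delta$ does not depend on $\Lambda$, both fail as $\Lambda\to\infty$. Hence $\mathcal E(M',U,N)$ is nowhere dense.

Let $M'$ run through the countably many diffeomorphism types of closed $n$-manifolds, $U$ through a countable base of $M$, and $N$ through the positive integers. Let $\mathcal G$ consist of the metrics of Lemma 3.1 that belong to none of these sets. It is residual.

Let $g\in\mathcal G$, and let $(M',g')$ be a $C^k$ Riemannian manifold with a $C^{k-1}$ conjugate flow. If $I_g(x)\notin I_{g'}(M')$ for some $x$, then (1) holds for some $U$ and all large $N$. This would put $g$ in $\mathcal E(M',U,N)$. Thus $I_g(M)\subset I_{g'}(M')$, and Lemma 3.2 gives the isometry. $\square$

### 3.6 Proof of Part (2) of Theorem 2.2

Add to Definition 3.3 the requirement that $\varphi$ be bounded by $N$ in $C^{k-1,1/N}$. This condition is preserved under the limits we have taken.

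In place of Proposition 3.6, take $T_\pm=\pm1$ and any fixed ball $B$ with property (1) of that proposition. Property (2) then holds trivially. Proposition 3.9 and Lemmas 3.10 and 3.11 do not use property (3), so for one fixed large $\Lambda$ they give a positive lower bound for $[\varphi_\rho]_r$ or $[\beta_\rho]_{r-1}$ at one of the ends.

The top derivatives of $\varphi_\rho$ and $\beta_\rho$ are now equicontinuous. By Lemma 3.12 both quantities tend to zero, a contradiction. The modified sets $\mathcal E$ are therefore nowhere dense for every $M$, and we conclude as in Subsection 3.5. $\square$

## References

[A] D. V. Anosov, *On generic properties of closed geodesics*, Math. USSR Izv. 21 (1983), 1–29.

[BB] M. Berger and R. Bott, *Sur les variétés à courbure strictement positive*, Topology 1 (1962), 301–311.

[BCG] G. Besson, G. Courtois and S. Gallot, *Entropies et rigidités des espaces localement symétriques de courbure strictement négative*, Geom. Funct. Anal. 5 (1995), 731–799.

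[BCR] J. Bochnak, M. Coste and M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BCW] C. Bonatti, S. Crovisier and A. Wilkinson, *The $C^1$ generic diffeomorphism has trivial centralizer*, Publ. Math. IHÉS 109 (2009), 185–244.

[Bo] J.-M. Bony, *Calcul symbolique et propagation des singularités pour les équations aux dérivées partielles non linéaires*, Ann. Sci. École Norm. Sup. 14 (1981), 209–246.

[BG] Yu. A. Brudnyi and M. I. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR Izv. 7 (1973), 345–356.

[BM] K. Burns and V. S. Matveev, *Open problems and questions about geodesics*, arXiv:1308.5417.

[CL] M. Cekić and T. Lefeuvre, *Generic injectivity of the X-ray transform*, arXiv:2107.05119.

[C] C. B. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990), 150–169.

[CK] C. B. Croke and B. Kleiner, *Conjugacy and rigidity for manifolds with a parallel vector field*, J. Differential Geom. 39 (1994), 659–680.

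[GMS] C. Gordon, Y. Mao and D. Schueth, *Symplectic rigidity of geodesic flows on two-step nilmanifolds*, Ann. Sci. École Norm. Sup. 30 (1997), 417–427.

[GU] A. Greenleaf and G. Uhlmann, *Nonlocal inversion formulas for the X-ray transform*, Duke Math. J. 58 (1989), 205–240.

[GL] C. Guillarmou and T. Lefeuvre, *The marked length spectrum of Anosov manifolds*, Ann. of Math. 190 (2019), 321–344.

[J] J. Justin, *Groupes et semi-groupes à croissance linéaire*, C. R. Acad. Sci. Paris 273 (1971), 212–214.

[MM] J. Milnor and J. Moore, *On the structure of Hopf algebras*, Ann. of Math. 81 (1965), 211–264.

[O] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990), 151–162.

[P] G. P. Paternain, *Geodesic Flows*, Birkhäuser, 1999.

[S] T. Sunada, *Riemannian coverings and isospectral manifolds*, Ann. of Math. 121 (1985), 169–186.

[VS] M. Vigué-Poirrier and D. Sullivan, *The homology theory of the closed geodesic problem*, J. Differential Geom. 11 (1976), 633–644.

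[Z] S. Zelditch, *Survey of the inverse spectral problem*, arXiv:math/0402356.
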